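\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent\textsc{Proof:}\ }{\hfill$\square$\vskip1em}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\Zb}{{\overline{\mathbb Z}}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ab}{{\operatorname{ab}}}

\title{A de Franchis theorem for the tower of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

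\begin{abstract}
By a theorem of de Franchis, a modular curve $X(N)$ has only finitely many
nonconstant maps to a given curve $C$ of genus $g\geq2$.
When $N$ varies, one such map gives rise to infinitely many,
because the group $\GL_2(\Q)^+$ acts on them.

In this paper we prove that the nonconstant maps from all the curves $X(N)$ to $C$
form finitely many orbits, unless the jacobian of $C$ is isogenous to the $g$-th power
of an elliptic curve with complex multiplication.
The exception cannot be removed: the Fermat quartic has infinitely many orbits,
which come from a Picard modular surface.
For maps defined over a finite extension of $\Q^\ab$ there is no exception.

The result is deduced from a finiteness theorem for power series with integral coefficients
that converge in the unit disc and parametrize $C$. Modularity plays no role in that theorem.

As an application, every map $X_1(N)\to C$ over a given number field is obtained
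from a finite list by a substitution $q\mapsto q^d$,
and only finitely many twists of $C$ are dominated by curves $X_1(N)$.
We spell out the case of the curves of genus 2 with automorphisms $D_8$ or $D_{12}$.
\end{abstract}

\section{Preliminaries on modular parametrizations}

We collect here the notation, the facts about modular curves that will be needed,
and the earlier work on the problem. General references are \cite{bggp} and \cite{di}.

We fix $\Qb\subset\C$, and denote by $\Zb$ its ring of integers
and by $\mu$ the group of all roots of unity.
For a number field $K$ we put $K^c=K(\mu)$.
The \emph{house} of $c\in\Qb^g$ is the maximum of the euclidean norms $|{}^\sigma c|$
for $\sigma\in G_\Q$, and $\|c\|^2$ is the average of the numbers $|{}^\sigma c|^2$.
A nonzero $c\in\Zb^g$ has $\|c\|\geq1$.
For $\tau$ in the upper half plane $\HH$ and $r\in\Q$ we write $q^r=e^{2\pi ir\tau}$.

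Throughout, $C$ is a smooth projective curve of genus $g\geq2$.
A \emph{modular parametrization} of $C$ is a nonconstant holomorphic map $\pi:\HH\to C(\C)$
invariant under some $\Gamma(N)$.
By Picard's theorem it comes from a morphism $X(N)\to C$,
and by the theorem of de Franchis and Severi both $C$ and $\pi$ are defined over $\Qb$.
We say that $\pi$ is \emph{equivalent} to $\pi\circ\gamma$ for all $\gamma\in\GL_2(\Q)^+$,
and \emph{affinely equivalent} to $\pi(r\tau+b)$ for all $r\in\Q_{>0}$ and $b\in\Q$.

The map $\pi(N\tau)$ factors through $X_1(N^2)$.
Fields of definition and Galois conjugates of $\pi$ refer to this morphism,
and to the $\Q$-model of $X_1(N^2)$ whose functions are those with rational $q$-expansion.
We use two facts about these curves.
\begin{itemize}
\item For $N\geq5$ the curve $X_1(N)$ has a smooth, non-proper model over $\Z$
in which the cusp $\infty$ is a section with completion $\operatorname{Spf}\Z[[q]]$
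(\cite[Section 9.3]{di}).
\item The gonality of $Y=X_1(N)$ is at least $(g(Y)-1)/10$ (Abramovich \cite{abr}).
\end{itemize}

\paragraph{Maps from modular curves.}
Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{bggp} proposed to look for
a form of the de Franchis--Severi theorem that is uniform in the tower of modular curves.
That theorem has two halves, finiteness of the targets and finiteness of the maps to a given target.
They formulated the first half as a conjecture, and proved it over $\Q$
for maps that involve only newforms and for certain restricted sets of levels.
Maps from $X_0(p)$ are studied by Derickx and Orli\'c \cite{do},
automorphisms by Dose, Lido and Mercuri \cite{dlm},
and maps of arbitrary level to elliptic curves over $\Q$ by Jeon and Kwon \cite{jk}.

This paper deals with the second half, with no restriction on the level.
We will see in Theorem \ref{main} that
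\emph{a curve with infinitely many inequivalent modular parametrizations
has jacobian isogenous to $E^g$, for an elliptic curve $E$ with complex multiplication},
and in Theorem \ref{fermat} that such curves exist.
The proof uses a compactness argument and gives no bound for the levels.

\section{Integral discs on a curve}

In this section and the next two, $C$ is defined over a number field $K$
and is embedded in its jacobian $A$ by means of a $K$-rational point.
No nonzero translation of $A$ preserves $C$.
After enlarging $K$ we assume that $A$ is semistable
and that the Lie algebra of its N\'eron model $\mathcal A$ is free.
The completion of $\mathcal A$ along the zero section is then given by
a formal group law $\oplus$ over $O_K$ in coordinates $x=(x_1,\dots,x_g)$,
with logarithm $\lambda(x)=x+\cdots\in K[[x]]^g$.
We keep these coordinates when $K$ is enlarged further.

Let $F$ be a series without constant term and with coefficients in $\Qb^g$.
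We denote by $\exp F$ the point of $A$ with formal coordinates $\lambda^{-1}(F)$,
and we call $F$ \emph{admissible} if $\lambda^{-1}(F)$ has coefficients in $\Zb^g$.
Admissible series form a group under addition, and
\begin{equation}\label{linear}
\text{an admissible series of order $r$ has integral coefficients in degrees less than $2r$.}
\end{equation}

\begin{definition}
An \emph{integral disc} on $C$ is a nonzero admissible series $F=\sum_{r>0}c_rq^r$,
with exponents in some $\frac1D\Z$ and coefficients in some number field, such that
\begin{enumerate}
\item $P+\exp F$ lies on $C$ for some $P\in C(\Qb)$, and
\item all the conjugate series ${}^\sigma F$, $\sigma\in G_\Q$, converge on $\HH$.
\end{enumerate}
The point $P$ is determined by $F$ and is called its \emph{center}.
The discs $F(\tau)$ and $F(r\tau+b)$, with $r\in\Q_{>0}$ and $b\in\Q$, are called affinely equivalent.
\end{definition}

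These objects are in the spirit of \cite{bc} and \cite{cdt}.
They belong to the limiting case, in which no convergence beyond the unit disc is assumed.
The next lemma is the argument by which the Manin constant is shown to be an integer \cite{edi}.

\begin{lemma}\label{todisc}
If $\pi$ is a modular parametrization of $C$, then
$\pi=\pi(\infty)+\exp F$ for an integral disc $F$.
\end{lemma}

\begin{proof}
After rescaling $\tau$ we may assume that $\pi$ is a morphism $X_1(N)\to C$
over a number field $K'\supseteq K$.
The map $\pi-\pi(\infty)$ extends from the smooth model of $X_1(N)$
to the N\'eron model of $A$ over $O_{K'}$.
By semistability the latter has the same formal group as $\mathcal A\otimes O_{K'}$.
Hence $F$ is admissible.
The series ${}^\sigma F$ converges because its coordinates are the integrals
of regular differentials of $X_1(N)$.
\end{proof}

\paragraph{An upper bound and a lower bound.}
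Everything that follows rests on the comparison of two estimates.
The first one is where the hypothesis $g\geq2$ enters.

\begin{lemma}\label{upper}
There is a constant $B$ such that every integral disc on $C$ satisfies
$$\sum_{X\leq r\leq2X}|{}^\sigma c_r|^2\leq B\qquad\text{for all $X>0$ and $\sigma\in G_\Q$.}$$
\end{lemma}

\begin{proof}
The series ${}^\sigma F$ defines a holomorphic map from $\HH$
to one of the finitely many compact hyperbolic surfaces ${}^\sigma C(\C)$.
By the Schwarz--Pick lemma, $\operatorname{Im}(\tau)\,|{}^\sigma F'(\tau)|$
is bounded independently of $F$, $\sigma$ and $\tau$.
Apply Parseval's identity on the line $\operatorname{Im}\tau=1/X$.
\end{proof}

The second one is a uniform version, for maps to $A$, of the theorem of Salem \cite{salem}
and Cantor \cite{cantor} that an integral power series of bounded characteristic is rational.
We follow their method.

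\begin{proposition}\label{lower}
For every $T>0$ there is an integer $J$ with the following property.
If $F=\sum_{n\geq e}c_nw^n$, with $e\geq1$ and $c_e\neq0$, is admissible modulo $w^{Je+1}$, then
$$\sum_{n\leq Je}\|c_n\|^2>T.$$
\end{proposition}

\begin{proof}
The scheme $\mathcal A$ is quasi-projective and $O_K$ has finite class group.
Hence a suitable power of an ample sheaf has a section that vanishes nowhere on the zero section.
It gives an embedding $(1:f_1:\dots:f_m)$ of $A$ in $\mathbb P^m$ with all $f_i\in O_K[[x]]$.
Let $d$ bound the degrees of a system of equations for the image.
For each $\sigma$ there are theta functions on $\C^g$ with
$${}^\sigma f_i\circ\exp=\theta_i/\theta_0,\qquad\theta_0(0)=1,\qquad
\log|\theta_i(z)|\leq\kappa(1+|z|^2)\quad(0\leq i\leq m),$$
where $\kappa$ does not depend on $\sigma$.

Suppose that the sum in the statement is at most $T$.
We may discard the terms of degree greater than $Je$, so that $F$ is a polynomial.
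Put $T_\sigma=\sum|{}^\sigma c_n|^2$.
Let $Q_\sigma$ be a polynomial whose real part on $|w|=1$ is $\kappa(1+|{}^\sigma F|^2)$.
The functions
$$u_i=e^{-Q_\sigma}\theta_i({}^\sigma F)\quad(1\leq i\leq m),\qquad
v=e^{-Q_\sigma}\theta_0({}^\sigma F)$$
are bounded by 1 on the unit disc, and $\log|v(0)|=-\kappa(1+T_\sigma)$.
Let $p_{n,\sigma}$ be the sum of the squared absolute values of their $n$-th Taylor coefficients,
and let $p_n$ be its average over $\sigma$. Then $\sum p_n\leq m+1$.

Fix $i$, and write $u=u_i$ and $f_i(\exp F)=\sum a_nw^n$.
The Hankel determinant $H_k=\det(a_{s+t+1})_{0\leq s,t<k}$ is an algebraic integer for $2k\leq Je$.
Consider the coefficients of $w^sz^t$, for $s,t<k$, in the identity
$$v(w)v(z)\sum_{s,t}{}^\sigma a_{s+t+1}w^sz^t=
v(z)\frac{u(w)-u(z)}{w-z}-u(z)\frac{v(w)-v(z)}{w-z}.$$
On the left they form a matrix of determinant $v(0)^{2k}\,{}^\sigma H_k$.
On the right, multiplication by $u(z)$ or $v(z)$ is a triangular operator of norm at most 1.
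So the sum of the squared absolute values of the entries is at most $2\sum_{n<2k}np_{n,\sigma}$.
Hadamard's inequality gives
$$\frac1k\log|{}^\sigma H_k|\leq2\kappa(1+T_\sigma)+
\frac12\log\Big(\frac2k\sum_{n<2k}np_{n,\sigma}\Big).$$
Average over $\sigma$ and use the concavity of the logarithm.
We find that $H_k\neq0$, with $2k\leq Je$, implies
$$S_k:=\frac1k\sum_{n<2k}np_n\geq\delta:=\tfrac12e^{-4\kappa(1+T)}.$$
Now $S_k\leq2S_{2^j}$ for $2^{j-1}<k\leq2^j$, and $\sum_jS_{2^j}\leq4(m+1)$.
Hence at most $8(m+1)/\delta$ of these dyadic intervals contain a $k$ with $S_k\geq\delta$.
Put $L=md+1$. If $J$ is large in terms of $T$, there is an integer $k_0\geq e$,
with $2Lk_0\leq Je$, such that $H_k=0$ for $k_0<k\leq Lk_0$ and for every $i$.

We conclude by Kronecker's argument. Let $s\leq k_0$ be maximal with $H_s\neq0$, where $H_0=1$.
The numbers $a_1,\dots,a_{2s}$ satisfy a unique linear recurrence of length $s$.
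If it first fails at $a_n$, with error $\varepsilon\neq0$,
then $H_{n-s}=\pm H_s\varepsilon^{n-2s}\neq0$, and so $n>Lk_0$.
Thus $f_i(\exp F)$ is congruent modulo $w^{Lk_0+1}$
to a rational function $R_i$ of degree at most $k_0$.
An equation of $A$ evaluated at $(R_1,\dots,R_m)$ has degree at most $mdk_0$
and a zero of higher order, so it vanishes.
As $A$ contains no rational curve, the $R_i$ are constant.
This contradicts $c_e\neq0$.
\end{proof}

\section{Classification of discs over cyclotomic fields}

The aim of this section is to show that the integral discs with coefficients in $K^c$
fall into finitely many affine classes.
From a sequence of discs we construct a limit, which is a series in several variables.
We then prove that it involves only one variable,
and finally that a series in one variable cannot be a limit of other discs.
The model is Salem's use of compactness for Pisot numbers \cite{salem}.
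The idea of turning roots of unity into variables is that of Dvornicich and Zannier \cite{dz}.

\paragraph{The limit of a sequence of discs.}
Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers.
``Almost all $n$'' refers to $\mathcal U$,
and the \emph{limit} of a sequence is its class in the ultraproduct.
The torsion subgroup $\mu$ of $\mu^{\mathcal U}$ is divisible,
so we can write $\mu^{\mathcal U}=\mu\times V$ with $V$ uniquely divisible.

We need Loxton's theorem \cite{loxton}, in the form of \cite[Theorem L]{dz}.
\emph{There is a finite set $S\subset K$ such that every integer of $K^c$
is a sum of terms $s\zeta$, with $s\in S$ and $\zeta\in\mu$,
whose number is bounded in terms of $K$ and the house of the integer.}

\begin{lemma}\label{ring}
The subring of $\Qb^{\mathcal U}$ generated by $\Qb$ and $V$ is the group ring $\Qb[V]$.
If a sequence $(a_n)$ has limit $\sum\alpha_zz\in\Qb[V]$,
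then $\|a_n\|^2$ tends to $\sum\|\alpha_z\|^2$ along $\mathcal U$.
Every sequence of integers of $K^c$ of bounded house has its limit in $\Zb[V]$.
\end{lemma}

\begin{proof}
The average of the conjugates of a root of unity over a fixed number field
tends to 0 when its order tends to infinity.
This gives the second assertion, which implies that $V$ is linearly independent over $\Qb$.
The limits in the third assertion form a ring.
By Loxton's theorem this ring lies in $D^{-1}\Zb[V]$ for a fixed integer $D$.
By Gauss's lemma, applied to the powers of an element, it lies in $\Zb[V]$.
\end{proof}

A \emph{monomial} is a symbol $\mathfrak m=zq^r$ with $z\in V$ and $r\in\Q^{\mathcal U}$,
and its degree is $r$.
The monomials form a uniquely divisible group $\mathcal G$.
We consider the formal sums of monomials whose degrees are nonnegative and finite
(each is less than some real number), with finitely many terms below any real bound.
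They form an integral domain, in which the order, or lowest degree, is additive.
Every finitely generated subfield of the fraction field $\Qb(\mathcal G)$ of $\Qb[\mathcal G]$
lies in a field of rational functions over $\Qb$. Therefore
\begin{equation}\label{constant}
C'(\Qb(\mathcal G))=C'(\Qb)\qquad\text{for every curve $C'$ birational to $C$.}
\end{equation}

For the rest of the section, $(F_n)$ is a sequence of integral discs with coefficients in $K^c$,
rescaled so that all have order 1.

\begin{lemma}\label{limit}
The termwise limit $F=\sum c_{\mathfrak m}\mathfrak m$ of the $F_n$ exists,
is an admissible series of order 1, and satisfies
\begin{equation}\label{dyadic}
\sum_{X\leq\deg\mathfrak m\leq2X}\|c_{\mathfrak m}\|^2\leq B\qquad\text{for all real $X>0$.}
\end{equation}
Almost all the $F_n$ have the same center.
\end{lemma}

\begin{proof}
Let $\Sigma_n$ be the additive semigroup generated by the exponents of $\varphi_n=\lambda^{-1}(F_n)$.
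It contains the exponents of $F_n$.
At a minimal generator of $\Sigma_n$ the series $F_n$ and $\varphi_n$ have the same coefficient,
which is nonzero and integral.
By Lemma \ref{upper} there are at most $B$ minimal generators in each interval $[X,2X]$,
and there are none below 1.
Hence, for fixed $X$, the number of terms of degree at most $X$ in $F_n$ and $\varphi_n$ is bounded.
Their coefficients have bounded house, by Lemma \ref{upper} and the formula $\varphi_n=\lambda^{-1}(F_n)$.
We take the limits of these exponents and coefficients, and let $X$ grow.
Lemma \ref{ring} gives the first assertion.

Let $P\in C(\Qb^{\mathcal U})$ be the limit of the centers.
The point $\exp F$ is nonconstant and lies on $C-P$, so $C-P$ is its Zariski closure.
As a series in $q$, $F$ has coefficients in $\Qb(V)$.
So $C-P$, and with it $P$, is defined over this field.
By (\ref{constant}) we have $P\in C(\Qb)$.
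\end{proof}

We keep the letter $P$ for the common center.
Let $\omega_1,\dots,\omega_g$ be the differentials of $C$ given by the coordinates of $\lambda$,
numbered so that $\omega_1(P)\neq0$.
In terms of the local parameter $u=\int_P\omega_1$, write $(\int_P\omega_i)_i=G(u)$.
Then $F$ and almost all the $F_n$ satisfy
\begin{equation}\label{graph}
F=G(u),\qquad\text{with $u$ the first coordinate of the series.}
\end{equation}
The coordinates of $h=(G',G'')$ are the rational functions
$\omega_i/\omega_1$ and $d(\omega_i/\omega_1)/\omega_1$.
They generate the function field of $C$;
those of the second kind are needed only when $C$ is hyperelliptic
(see the proof of \cite[Proposition 2.11]{bggp}).

\paragraph{Rays.}
A \emph{ray} of $F$ is a set $\{\mathfrak m^s:s\in\Q_{>0}\}$ that contains a monomial of $F$.
The \emph{origin} of the ray is the least degree of a monomial of $F$ in it.

\begin{lemma}\label{gaps}
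For every $L>1$ there are arbitrarily large $X$ such that no ray of $F$ has its origin in $(X,LX]$.
\end{lemma}

\begin{proof}
By removing the terms of lowest degree one after another,
we write $\lambda^{-1}(F)$ as an $\oplus$-sum of terms $a_{\mathfrak m}\mathfrak m$
with $a_{\mathfrak m}\in\Zb^g$, as in Cartier's theory of formal groups.
The process is finite below every bound, since all the degrees are at least 1.
Thus $F=\sum\lambda(a_{\mathfrak m}\mathfrak m)$,
and each summand involves only powers of $\mathfrak m$.
It follows that the part of $F$ on any one ray is admissible.

Choose $T>B\log_2L$, and let $J$ be given by Proposition \ref{lower}.
On a ray with origin $b$, the monomials of $F$ of degree at most $Jb$
are integral powers of a single monomial $w$.
So they contribute more than $T$ to $\sum\|c_{\mathfrak m}\|^2$.
If the lemma were false there would be an $X_0$ such that, for every $k$,
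at least $k$ rays have origin at most $X_0L^k$. Then (\ref{dyadic}) would give
$$kT\leq B\big(1+\log_2(JX_0L^k)\big),$$
which fails for large $k$.
\end{proof}

\begin{proposition}\label{oneray}
The series $F$ has only one ray.
\end{proposition}

\begin{proof}
Let $d$ bound the degrees of a system of equations for the closure $C'$ of the image of $h$
in affine space, and let $k$ be the order of vanishing of $h(u)-h(0)$.
Fix $L>\max(3d,k+3)$.
Suppose that $F$ has more than one ray.
By Lemma \ref{gaps} there is an $X$ such that at least two rays have origin at most $X$
and none has origin in $(X,LX]$.
We work modulo the terms of degree greater than $LX$.

The finitely many rays that remain span a polyhedral cone in the $\Q$-vector space $\mathcal G$.
This cone contains no line, because the degree is positive on it.
So there is a homomorphism $\nu:\mathcal G\to\Q$ that vanishes on one of the rays
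and is positive on all the others.
Normalize it so that its least positive value on a remaining monomial of $F$ is 1.
Let $F_{(j)}$ be the part of $F$ with $\nu=j$, and let $u_j$ be its first coordinate.
On each ray $\nu$ is proportional to the degree.
Hence the terms of $F_{(1)}$ have degree at most $X$, and those of $F_{(2)}$ have degree at most $2X$.

Taylor's formula in (\ref{graph}) gives
$$F_{(0)}\equiv G(u_0),\qquad F_{(1)}\equiv G'(u_0)u_1,\qquad
F_{(2)}\equiv G'(u_0)u_2+\tfrac12G''(u_0)u_1^2.$$
In particular $u_0$ and $u_1$ are nonzero, of order at most $X$. Moreover
$$\Delta\,h(u_0)\equiv W,\qquad\text{where}\qquad\Delta=u_1^3,\quad
W=\big(u_1^2F_{(1)},\ 2u_1F_{(2)}-2u_2F_{(1)}\big).$$
All the terms of $\Delta$ and $W$ have degree at most $3X$.
A homogenized equation of $C'$, evaluated at $(\Delta,W)$,
is congruent to 0 and has all its terms of degree at most $3dX<LX$. So it vanishes.
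Thus $W/\Delta$ is a point of $C'$, and by (\ref{constant}) it is a constant $h_0$.
Then $\Delta\,(h(u_0)-h_0)\equiv0$.
But this series has order at most $3X+kX<LX$, a contradiction.
\end{proof}

\begin{theorem}\label{discs}
Up to affine equivalence, there are only finitely many integral discs on $C$
with coefficients in $K^c$.
\end{theorem}

\begin{proof}
Otherwise we can take the $F_n$ pairwise inequivalent.
By Proposition \ref{oneray} their limit is $F=\sum c_s(zq)^s$,
with $z\in V$ and rational exponents $s\geq1$.
The series $F_0=\sum c_sq^s$ is admissible and satisfies (\ref{dyadic}) and (\ref{graph}).
Given $X$, let $D$ be a common denominator of its exponents up to $X$,
and represent $z^{1/D}$ by a sequence $(\zeta_n)$ of roots of unity.
For almost all $n$, a rational translation of $\tau$ that multiplies $q^{1/D}$ by $\zeta_n^{-1}$
makes $F_n$ agree with $F_0$ up to degree $X$.
So, after passing to a subsequence and translating, we may assume that
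all the $F_n$ have center $P$ and that $F_n-F_0$ is nonzero of order $r_n\to\infty$.

By (\ref{linear}), Lemma \ref{upper} and (\ref{dyadic}),
the series $F_n-F_0$ has at most $4B$ terms of degree less than $2r_n$.
Now let $u_n$ and $u_0$ denote the first coordinates of $F_n$ and $F_0$. By (\ref{graph}),
$$F_n-F_0\equiv G'(u_0)(u_n-u_0)\pmod{q^{2r_n}}.$$
Let $\xi$ be the second coordinate of $G'(u_0)$, the pullback of the nonconstant function $\omega_2/\omega_1$.
Dividing by $q^{r_n}$ we get
$$\xi\,a_n\equiv b_n\pmod{q^{r_n}},$$
where $a_n$ and $b_n$ have at most $4B$ terms, with nonnegative exponents,
and $a_n$ has nonzero constant term.

Pass to a subsequence along which each of these exponents is either constant
or takes every value only finitely often.
Let $a_n^0$ and $b_n^0$ be the parts with constant exponents.
For $X$ and $D$ as above, keep in the congruence only the exponents in $\frac1D\Z\cap[0,X]$.
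This shows that $\xi a_n^0$ and $b_n^0$ agree up to degree $X$ when $n$ is large.
The pairs $(a,b)$ with the given constant exponents such that $\xi a$ and $b$ agree up to degree $X$
thus form a nonzero vector space of finite dimension, which decreases as $X$ grows.
Hence $\xi a=b$ for some nonzero pair,
and $\xi$ is a rational function of a fractional power of $q$.

It follows that $u_0$, and so $F_0$, is a power series $\sum c'_nw^n$ in some $w=q^{1/D'}$,
with coefficients in a number field.
By (\ref{dyadic}) every conjugate ${}^\sigma F_0$ converges for $|w|<1$,
and defines a holomorphic map from the unit disc to ${}^\sigma C(\C)$.
The fibers of this map have bounded cardinality,
because ${}^\sigma\xi$ is a nonconstant rational function of $w$.
So its area is finite, that is, $\sum n|{}^\sigma c'_n|^2<\infty$.
Then $\sum\|c'_n\|^2<\infty$, contrary to Proposition \ref{lower}.
\end{proof}

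\section{Parametrizations over the complex numbers}

To apply Theorem \ref{discs} we have to control fields of definition.
Those of the homomorphisms between modular jacobians are well known
(compare \cite[Section 2]{dlm}), and we recall the argument.

\begin{lemma}\label{fields}
After enlarging $K$, the variety $A$ is $K$-isogenous to a product of absolutely simple
varieties $A_i$ with the following property, for all $N$.
If $A_i$ is an elliptic curve with complex multiplication by $M$,
then $M\subset K$ and every homomorphism $J_1(N)\to A_i$ is defined over $KM^\ab$.
Otherwise every such homomorphism is defined over $K^c$.
In particular, every modular parametrization of $C$ is defined over $K^\ab$.
\end{lemma}

\begin{proof}
We may assume that $A_i$ is a factor of the abelian variety $A_f$ of some newform $f$,
and that a map $A_i\to A_f$ with finite kernel is defined over $K$.
It is then enough to consider the homomorphisms $A_{f'}\to A_f$, for all newforms $f'$.

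If $f$ has complex multiplication by $M$, then $A_f$ is isogenous over $\Qb$
to a power of an elliptic curve with complex multiplication by $M$ (\cite{shimura}),
and $G_M$ acts on its Tate module through an abelian group.
If $f$ has no complex multiplication, its Tate module is, over $\Qb_\ell$,
a sum of two-dimensional representations that remain irreducible on every open subgroup (\cite{ribet}).
So there are nonzero homomorphisms only if $f'$ is of the same kind as $f$.
In the first case $\Gal(\Qb/M^\ab)$ acts trivially on both Tate modules.
In the second, the maps between two constituents that commute with some open subgroup
form a space of dimension at most 1, on which $\Gal(\Qb/\Q^\ab)$ must act trivially.
For the last assertion, a map $X_1(N)\to C$ is determined by the nonzero homomorphism it induces.
\end{proof}

\paragraph{Two steps towards a cyclotomic field.}
The first step shows that a single differential almost determines a parametrization.
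The second one shows that an extension of finite exponent can be replaced by a finite extension.

\begin{lemma}\label{few}
Let $\omega$ and $\eta$ be nonzero regular differentials on $C$ and on $Y=X_1(N)$, respectively.
At most $40g^2$ morphisms $\pi:Y\to C$ satisfy $\pi^*\omega=\eta$.
\end{lemma}

\begin{proof}
Near a zero $P_0$ of $\omega$ write $\omega=d(t^k)$, with $t$ a local coordinate and $2\leq k<2g$.
For each $y\in Y$, at most $k$ of our morphisms send $y$ to $P_0$, because $(t\circ\pi)^k=\int_y\eta$.
For each $\pi$, the number of zeros of $\eta$ in $\pi^{-1}(P_0)$, counted with multiplicity,
is at least $\deg\pi$.
Since $C$ has gonality at most $g$, Abramovich's bound gives $\deg\pi\geq(g(Y)-1)/(10g)$.
As $\eta$ has $2g(Y)-2$ zeros, there are at most $20gk$ morphisms.
\end{proof}

\begin{proposition}\label{kummer}
Let $j\geq3$, and assume that $K$ contains the $j$-th roots of unity.
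Let $L$ be an extension of $K^c$ inside $K^\ab$ whose Galois group is killed by $j$.
Then the integers of $L$ with house less than a given bound generate a finite extension of $K^c$.
\end{proposition}

\begin{proof}
For a prime $p$ let $I_p\subset\Gal(K^\ab/K)$ be the group generated by the inertia groups above $p$,
and let $I_p^0=I_p\cap\Gal(K^\ab/K^c)$.
By class field theory these are the images of $(O_K\otimes\Z_p)^*$ and of its elements of norm 1,
and the $I_p^0$ topologically generate a subgroup of finite index of $\Gal(K^\ab/K^c)$.
Each $I_p^0$ acts on $L$ through a group of order at most $j^{2[K:\Q]}$.
So it suffices to prove that $I_p^0$ fixes our integers for all large $p$.

Suppose that this is false. Forming Lagrange resolvents, we obtain primes $p_n\to\infty$
and nonzero integers $a_n\in L$ of bounded house,
such that $I_{p_n}^0$ acts on $a_n$ by a nontrivial character.
Write $p$ for $p_n$, and let $k_n$ be the fixed field of $I_p$.
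It is unramified at $p$ for large $n$, and the fixed field of $I_p^0$ is $k_n(\mu_{p^\infty})$.

An integer of $k_n(\mu_{p^\infty})$ is a finite sum $\beta=\sum\beta_\zeta\zeta$,
with $\zeta\in\mu_{p^\infty}$ and $\beta_\zeta$ integers of $k_n$. As in \cite{cassels},
$$(p-1)\|\beta\|^2=\sum\|\beta_\zeta-\beta_{\zeta'}\|^2,$$
the sum being over the unordered pairs such that $\zeta/\zeta'$ has order $p$.
We may assume that 0 is a most frequent value of $\beta_\zeta$ on each coset of $\mu_p$.
Then a coset with $t$ nonzero coefficients contributes at least $pt/2$ to the sum.
So, if the house of $\beta$ is bounded, the number of nonzero $\beta_\zeta$ is bounded,
and so are the $\|\beta_\zeta\|$.
Let $\mathbf k$ and $V'$ be the ultraproducts of the fields $k_n$ and of the groups $\mu_{p_n^\infty}$.
The group $V'$ is uniquely divisible, and by the formula it is linearly independent over $\mathbf k$.
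We have shown that every sequence of such integers with bounded house
has its limit in the group ring $\mathbf k[V']$.

Let $a$ be the limit of the $a_n$, so that $a^j\in\mathbf k[V']$.
Fix a total order on the group $V'$, and let $c$ be the leading coefficient of $a^j$.
Factorization in a ring of Laurent polynomials gives $a^j=c\,b\,y^j$,
where $b$ and $y$ have leading coefficient 1 and $b$ has no factor of multiplicity $\geq j$.
The last property persists in every larger Laurent subring $\mathbf k[V_1]$,
since that ring is smooth over the first one.

Choose $\sigma_n\in I_{p_n}$ that acts on $\mu_{p_n^\infty}$ by squaring, and let $\sigma$ be the limit.
As $K^\ab/K$ is abelian, the integer ${}^{\sigma_n}a_n\cdot a_n^{j-1}$ is fixed by $I_{p_n}^0$.
Hence ${}^\sigma a/a$ lies in the fraction field of $\mathbf k[V']$,
and ${}^\sigma b/b$ is a $j$-th power there.
So ${}^\sigma b$ and $b$ differ by a unit of $\mathbf k[V']$.
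But $\sigma$ squares the ratio of the highest to the lowest monomial of $b$.
Therefore $b\in V'$.

The element $a/(b^{1/j}y)$ is represented by numbers $\gamma_n\in K^\ab$
that are not fixed by $I_{p_n}$,
and whose powers $\gamma_n^j=c_n$ are nonzero integers of $k_n$ with $\|c_n\|$ bounded.
The inertia group of some prime $\mathfrak p\mid p_n$ of $K$ moves $\gamma_n$.
It is the inertia group of every prime of $K^\ab$ above $\mathfrak p$, and $p_n\nmid j$.
So $c_n$ is a unit at none of these primes.
As $k_n/K$ is unramified at $\mathfrak p$, we conclude that $\mathfrak p$ divides $c_n$.
Then $\|c_n\|\geq p_n^{1/[K:\Q]}$ for almost all $n$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $C$ be a curve of genus $g\geq2$ over a number field $K$.
\begin{enumerate}
\item For every $m$, the modular parametrizations of $C$ that are defined over
an extension of $K^c$ of degree at most $m$ form finitely many affine equivalence classes.
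\item Assume that the jacobian of $C$ is not isogenous over $\Qb$
to the $g$-th power of an elliptic curve with complex multiplication.
Then all the modular parametrizations of $C$ form finitely many affine equivalence classes,
and hence finitely many orbits under $\GL_2(\Q)^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
We enlarge $K$ as in Section 2 and in Lemma \ref{fields}.
The group $H=\Gal(K^\ab/K^c)$ acts on the parametrizations.
We claim that there is a $j\geq1$ such that $\sigma^j$ fixes those in the statement, for all $\sigma\in H$.
In the first case $j=m!$ will do. In the second case put $m=40g^2$.

Suppose that some $A_i$ is not an elliptic curve with complex multiplication,
and let $\omega\neq0$ be a differential of $C$ over $K$ that comes from $A_i$.
Then $\pi^*\omega$ is defined over $K^c$.
By Lemma \ref{few} the orbit of $\pi$ has at most $m$ elements, and again $j=m!$ will do.

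Otherwise two of the $A_i$ have complex multiplication by different fields $M$ and $M'$.
The same argument shows that $\sigma^{m!}$ fixes $\pi$
whenever $\sigma\in H$ is trivial on $M^\ab$ or on $M'^\ab$. Consider the group
$$\Gal(M^\ab M'^\ab/\Q^\ab)\subset\Gal(M^\ab/\Q^\ab)\times\Gal(M'^\ab/\Q^\ab).$$
An element of $G_\Q$ that is trivial on $M$ but not on $M'$ conjugates $(x,x')$ into $(x,x'^{-1})$.
So with $(x,x')$ this group contains $(x^2,1)$.
The image of $H$ in it has a finite index $e$.
Hence, for every $\sigma\in H$, the power $\sigma^{2e}$ is a product of two elements of $H$,
one trivial on $M^\ab$ and the other on $M'^\ab$.
The claim follows with $j=2e\cdot m!$.

We may assume that $j\geq3$ and that $K$ contains the $j$-th roots of unity.
By the claim, the discs $F=\sum c_rq^r$ of our parametrizations have coefficients
in one field $L$ as in Proposition \ref{kummer}.
Let $K_1\supseteq K$ be a number field such that $K_1^c$ contains all the integers of $L$
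with house at most $2\sqrt B$.
Suppose that ${}^\sigma F\neq F$ for some $\sigma\in\Gal(\Qb/K_1^c)$,
and let $\delta={}^\sigma c_r-c_r$ be the first nonzero coefficient of the difference.
By (\ref{linear}) and Lemma \ref{upper} it is integral, with house at most $2\sqrt B$.
So $\sigma$ fixes $\delta$, and ${}^{\sigma^n}c_r=c_r+n\delta$ for all $n$.
This is absurd, since $c_r$ is algebraic.
Thus all these discs have coefficients in $K_1^c$, and Theorem \ref{discs} applies.
\end{proof}

\section{The Fermat quartic}

We now show that the hypothesis in the second part of Theorem \ref{main} cannot be dropped.
Some quotients of the complex ball fiber over curves of genus at least 2 (see \cite{deraux}),
and a Picard modular surface contains infinitely many modular curves.
We need a fibration that is invariant under a congruence subgroup, and we write one down.
The family used for this, and its theta constants, were studied by Matsumoto \cite{matsumoto}.

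Consider the hyperelliptic curves of genus 3
$$v^2=u(u^2-a_1)(u^2-a_2)(u^2-a_3),\qquad a_i=b_i^2\quad\text{nonzero and distinct}.$$
The automorphism $(u,v)\mapsto(-u,\sqrt{-1}\,v)$ makes their first homology group
a hermitian lattice over $\Z[\sqrt{-1}]$ of signature $(2,1)$.
Let $U\subset\operatorname{Sp}_6$ be its special unitary group, an algebraic group over $\Q$,
and let $\mathbb B$ be the corresponding two-dimensional ball in the Siegel space of degree 3.
The family has two moduli, so by Torelli's theorem its periods fill a nonempty open subset of $\mathbb B$.

\begin{lemma}\label{theta}
There is a nonconstant holomorphic map $\Phi$ from $\mathbb B$ to the Fermat quartic
that is invariant under a congruence subgroup of $U(\Q)$.
\end{lemma}

\begin{proof}
By Thomae's formula (\cite[Chapter IIIa, Section 8]{mumford}),
each partition of the eight branch points into two sets $S,S'$ of four
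determines a theta constant whose eighth power is $\kappa\,\Delta(S)^2\Delta(S')^2$.
Here $\Delta$ is the product of the differences of the finite points of a set,
and $\kappa\neq0$ does not depend on the partition.
For $\{i,j,k\}=\{1,2,3\}$, let $\theta_{ijk}$ correspond to
$S=\{0,b_i,-b_i,b_j\}$ and $S'=\{\infty,b_k,-b_k,-b_j\}$. Then
$$\Delta(S)\Delta(S')=\pm4b_1b_2b_3\,a_i(a_i-a_j)(a_k-a_j).$$
After multiplication by eighth roots of unity, the quotients
$x=\theta_{213}/\theta_{231}$ and $y=\theta_{312}/\theta_{321}$ therefore satisfy
$$x^4=\frac{a_2-a_1}{a_2-a_3},\qquad y^4=\frac{a_3-a_1}{a_3-a_2}$$
on an open subset of $\mathbb B$. Hence $x^4+y^4=1$ on all of $\mathbb B$.
A meromorphic map from a complex manifold to a compact curve of positive genus is holomorphic.
Quotients of theta constants are invariant under the principal congruence subgroup
of level 8 of $\operatorname{Sp}_6(\Z)$.
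\end{proof}

\begin{theorem}\label{fermat}
The curve $x^4+y^4=1$ has infinitely many inequivalent modular parametrizations.
\end{theorem}

\begin{proof}
An indefinite hermitian space of dimension 3 over $\Q(\sqrt{-1})$ contains a hyperbolic plane.
This gives an embedding $\SL_2\to U$ over $\Q$
and an equivariant holomorphic embedding $\iota:\HH\to\mathbb B$.
For $\gamma\in U(\R)$ put $\pi_\gamma=\Phi\circ\gamma\circ\iota$.
If $\gamma\in U(\Q)$, then $\pi_\gamma$ is invariant under some $\Gamma(N)$,
so it is either constant or a modular parametrization.

Suppose that every parametrization is equivalent to one of $\pi_1,\dots,\pi_n$.
Choose a nonempty open subset $W$ of the image of $\Phi$
whose closure avoids the finitely many critical values of the $\pi_i$ and the images of their cusps.
By compactness there is an $\varepsilon>0$ such that
$|d\pi_i|\geq\varepsilon$ on $\pi_i^{-1}(W)$, for the hyperbolic metrics.
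This property is invariant under equivalence, so every parametrization has it.

Fix $\tau_0\in\HH$ and a point of $\Phi^{-1}(W)$ where $d\Phi\neq0$.
At this point choose a complex tangent line that is close to the kernel of $d\Phi$ but different from it.
The group $U(\R)$ is transitive on the complex tangent lines of $\mathbb B$.
So there is a $\gamma\in U(\R)$ with
$$\pi_\gamma(\tau_0)\in W,\qquad0<|d\pi_\gamma(\tau_0)|<\varepsilon.$$
These conditions are open, and $U(\Q)$ is dense in $U(\R)$. This is a contradiction.
\end{proof}

We do not know whether every curve with infinitely many inequivalent parametrizations
is dominated by a congruence ball quotient of dimension at least 2.

\section{Twists and curves of genus 2}

We finish with the consequences for maps from the curves $X_1(N)$ over a given field.
Such a map $\pi$ is a function of $q$.
We call it \emph{primitive} if the exponents of its disc have greatest common divisor 1.
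If their greatest common divisor is $d$, then $\pi(\tau/d)$ is invariant
under a congruence subgroup and under $\tau\mapsto\tau+1$.
So it is a primitive map from some $X_1(N')$, with the same field of definition.
Two primitive maps are affinely equivalent exactly when they differ by $q\mapsto\zeta q$, with $\zeta\in\mu$.

\begin{corollary}
Let $C$ be a curve of genus at least 2 over a number field $k$.
There are finitely many morphisms $\pi_i:X_1(N_i)\to C$ over $k$ such that
every nonconstant morphism $X_1(N)\to C$ over $k$, for every $N$,
is $\pi_i(q^d)$ for some $i$ and some $d\geq1$.
\end{corollary}

\begin{proof}
By Theorem \ref{main} the primitive maps over $k$ form finitely many affine classes.
If $\pi(q)$ and $\pi(\zeta q)$ are two of them, then $\zeta^n\in k$ for every exponent $n$ that occurs.
So $\zeta\in k$, and each class is finite.
\end{proof}

The next result answers \cite[Question 1.12]{bggp} for the twists of one curve,
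under either of the hypotheses of Theorem \ref{main}.

\begin{corollary}\label{twists}
Let $C$ be a curve of genus $g\geq2$ over a subfield $k$ of $\Qb$.
Assume either that $k$ lies in a finite extension of $\Q^\ab$,
or that the jacobian of $C$ is not isogenous over $\Qb$
to the $g$-th power of an elliptic curve with complex multiplication.
Then only finitely many $k$-twists of $C$ are dominated over $k$ by some $X_1(N)$.
\end{corollary}

\begin{proof}
Such a twist is given by a 1-cocycle $\xi:G_k\to\Aut(C)$ together with a map $\pi:X_1(N)\to C$,
which we may take primitive, such that ${}^\sigma\pi=\xi_\sigma\circ\pi$.
In particular $\pi$ has at most $|\Aut(C)|$ conjugates over $k$.
By Theorem \ref{main} we have $\pi(q)=\pi_i(\zeta q)$,
with $\pi_i$ in a fixed finite set of primitive maps.
The roots of unity $\varepsilon$ such that $\pi_i(\varepsilon q)=\alpha_i(\varepsilon)\circ\pi_i(q)$
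for some $\alpha_i(\varepsilon)\in\Aut(C)$ form a group on which $\alpha_i$ is injective.
So it is a finite group $\mu_{n_i}$.

Let $k'/k$ be a finite extension over which all the $\pi_i$ are defined
and which contains all the $\mu_{n_i}$.
For $\sigma\in G_{k'}$ we have ${}^\sigma\zeta/\zeta\in\mu_{n_i}$
and $\xi_\sigma=\alpha_i({}^\sigma\zeta/\zeta)$.
Thus $\zeta^{n_i}$ lies in the group $\mu(k')$ of roots of unity of $k'$,
and the restriction of $\xi$ to $G_{k'}$ depends only on $i$
and on the class of $\zeta^{n_i}$ in the finite group $\mu(k')/\mu(k')^{n_i}$.
A cocycle is determined by this restriction and by its values on a set of coset representatives.
Hence there are finitely many possibilities for $\xi$.
\end{proof}

\paragraph{Curves with automorphisms $D_8$ or $D_{12}$.}
Cardona and Quer \cite{cq} classified the twists of the curves
$$Y^2=X^5+X^3+tX,\qquad Y^2=X^6+X^3+t,\qquad t\neq0,1/4,$$
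and determined those over $\Q$ whose jacobian is of $\GL_2$-type.
The jacobians are isogenous over $\Qb$ to squares of elliptic curves.
For $t\in\Q$ these elliptic curves have complex multiplication
only for the finitely many values listed in \cite[Section 5]{cq},
and otherwise they are $\Q$-curves of degree 2 or 3.
For every rational $t$ outside those lists, Theorem \ref{main} shows that the curve has only
finitely many inequivalent modular parametrizations over $\C$.
For every rational $t\neq0,1/4$, Corollary \ref{twists} shows that only finitely many
of its twists over $\Q$ are dominated by a curve $X_1(N)$.
By contrast, the property of having a jacobian of $\GL_2$-type is preserved by hyperelliptic twists,
so it holds for infinitely many twists as soon as it holds for one.

\begin{thebibliography}{99}
\bibitem{abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves},
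Internat. Math. Res. Notices (1996), no. 20.
\bibitem{bggp} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez, B. Poonen,
\emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. 127 (2005).
\bibitem{bc} J.-B. Bost, F. Charles,
\emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.
\bibitem{cdt} F. Calegari, V. Dimitrov, Y. Tang, \emph{The unbounded denominators conjecture},
J. Amer. Math. Soc. 38 (2025).
\bibitem{cantor} D. G. Cantor, \emph{Power series with integral coefficients},
Bull. Amer. Math. Soc. 69 (1963).
\bibitem{cq} G. Cardona, J. Quer,
\emph{Curves of genus 2 with group of automorphisms isomorphic to $D_8$ or $D_{12}$},
arXiv preprint (2002).
\bibitem{cassels} J. W. S. Cassels,
\emph{On a conjecture of R. M. Robinson about sums of roots of unity}, J. Reine Angew. Math. 238 (1969).
\bibitem{deraux} M. Deraux, \emph{Forgetful maps between Deligne--Mostow ball quotients},
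Geom. Dedicata 150 (2011).
\bibitem{do} M. Derickx, P. Orli\'c,
\emph{Morphisms on the modular curve $X_0(p)$ and degree 6 points}, arXiv:2506.21166.
\bibitem{di} F. Diamond, J. Im, \emph{Modular forms and modular curves},
in Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17 (1995).
\bibitem{dlm} V. Dose, G. M. Lido, P. Mercuri, \emph{Automorphisms of general modular curves},
arXiv:2610.08998.
\bibitem{dz} R. Dvornicich, U. Zannier, \emph{Cyclotomic Diophantine problems
(Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007).
\bibitem{edi} B. Edixhoven, \emph{On the Manin constants of modular elliptic curves},
in Arithmetic algebraic geometry, Progr. Math. 89 (1991).
\bibitem{jk} D. Jeon, Y. Kwon, \emph{Strong Weil degree divisibility at higher levels}, arXiv:2608.06054.
\bibitem{loxton} J. H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. 22 (1972).
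\bibitem{matsumoto} K. Matsumoto, \emph{On modular functions in 2 variables attached to a family of
hyperelliptic curves of genus 3}, Ann. Scuola Norm. Sup. Pisa 16 (1989).
\bibitem{mumford} D. Mumford, \emph{Tata lectures on theta II}, Progr. Math. 43 (1984).
\bibitem{ribet} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus},
in Modular functions of one variable V, Lecture Notes in Math. 601 (1977).
\bibitem{salem} R. Salem, \emph{Power series with integral coefficients}, Duke Math. J. 12 (1945).
\bibitem{shimura} G. Shimura, \emph{On elliptic curves with complex multiplication as factors of the
Jacobians of modular function fields}, Nagoya Math. J. 43 (1971).
\end{thebibliography}
\end{document}
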